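\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemme}[te]{Lemma}
\newtheorem{qu}[te]{Question}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{rque}[te]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\title{Short witnesses and the elementary theory of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $G$ be an acylindrically hyperbolic group, with maximal finite normal subgroup $E(G)$. We prove that the inclusion of $G$ into the HNN extension $G\dot\ast_{E(G)}$, which is $G\ast\Z$ if $E(G)$ is trivial, preserves all first-order formulas. Andr\'e and Fruchter proved this for $\exists\forall\exists$-formulas and asked whether it holds in general. Our argument does not use the known solutions of Tarski's problem, so it also gives a new proof that non-abelian free groups are elementarily equivalent. As an application, no finitely generated acylindrically hyperbolic group is first-order rigid.
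\end{abstract}

\maketitle

\section{Introduction}

Can first-order logic distinguish a group $G$ from the free product $G\ast\Z$? For non-abelian free groups this is Tarski's problem, and the answer is no, by theorems of Sela \cite{Sel06} and of Kharlampovich and Myasnikov \cite{KM06}. Sela later reached the same conclusion for non-elementary torsion-free hyperbolic groups \cite{Sel09}, and for non-trivial free products other than the infinite dihedral group \cite{Sel10}. These proofs rest on a long analysis of the solutions of equations and of definable sets.

The groups just mentioned are \emph{acylindrically hyperbolic} in the sense of Osin \cite{Osi16}: they have a non-elementary acylindrical action on a hyperbolic space. So do non-elementary relatively hyperbolic groups, most mapping class groups, and $\mathrm{Out}(F_n)$ for $n\geq 2$. Such a group $G$ has a largest finite normal subgroup $E(G)$, see \cite[Theorem 2.24]{DGO17}. Since this subgroup is visible in the first-order theory, the group to be compared with $G$ is
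\[G\dot\ast_{E(G)}=\langle G,t \mid [t,e]=1 \text{ for all } e\in E(G)\rangle .\]

Andr\'e and Fruchter \cite{AF22} proved that every $\exists\forall\exists$-formula with parameters which holds in $G$ also holds in $G\dot\ast_{E(G)}$. The case of hyperbolic groups is due to Andr\'e \cite{And19}, and Coulon, Fournier-Facio and Ho \cite{CFH25} have since obtained the same conclusion for certain Tarski monsters. In \cite[Question 1.6]{AF22} it is asked whether the two groups are elementarily equivalent, and whether the embedding is elementary. We answer both questions.

\begin{te}\label{main}
Let $G$ be an acylindrically hyperbolic group. The inclusion of $G$ into $G\dot\ast_{E(G)}$ is an elementary embedding. In particular, the two groups have the same first-order theory.
\end{te}

\begin{rque}
The group $G$ may have torsion and need not be finitely generated. To our knowledge, the theorem was previously known only in the cases treated by Sela, and it is new even for hyperbolic groups with torsion. We use none of the results of \cite{AF22,KM06,Sel06,Sel09,Sel10}. Taking $G=F_n$ therefore gives a new proof that $F_n$ is an elementary subgroup of $F_{n+1}$ for $n\geq2$.
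\end{rque}

We obtain Theorem \ref{main} together with a more precise statement: the stable letter is a limit of elements of $G$, for all formulas at once.

\begin{te}\label{retract}
Let $G$ be an acylindrically hyperbolic group. There is a sequence of retractions $r_n\colon G\dot\ast_{E(G)}\to G$ such that, for every formula $\varphi$ and every tuple $\mathbf h$ of elements of $G\dot\ast_{E(G)}$, the following holds for all large $n$:
\[G\dot\ast_{E(G)}\models\varphi(\mathbf h)\iff G\models\varphi(r_n(\mathbf h)).\]
\end{te}

\subsection*{First-order rigidity, definable subgroups}
A finitely generated group is \emph{first-order rigid} if it is the only finitely generated group with its first-order theory. Many higher rank lattices have this property \cite{ALM19}. It fails for every finitely generated acylindrically hyperbolic group, for instance for $\mathrm{Out}(F_n)$ with $n\geq 2$.

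\begin{co}\label{rigid}
If $G$ is acylindrically hyperbolic, then $G$ is an elementary subgroup of $G\ast_{E(G)}(E(G)\times F_k)$ for every $k\geq 1$. If $G$ is finitely generated, these groups are pairwise non-isomorphic.
\end{co}

\begin{co}\label{connected}
If $G$ is acylindrically hyperbolic, then the centraliser of $E(G)$ is the smallest finite index subgroup of $G$ that is definable with parameters.
\end{co}

\subsection*{An outline of the proof}
We put a suitable length function $|\cdot|$ on $H=G\dot\ast_{E(G)}$ and prove that formulas have \emph{short witnesses}: if $\varphi(\mathbf h,y)$ has a solution $y$, it has one whose length is bounded linearly in the length of $\mathbf h$. Equivalently, in a saturated extension $M$ of $H$, the elements of length $O(s)$ form an elementary subgroup $\Lambda$, for every infinite integer $s$. The proof is an induction on the number of quantifiers.

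The group $\Lambda$ acts on a real tree $T$, and the stabiliser $\Gamma$ of the base point consists of the elements of length $o(s)$. We single out a subgroup $\Theta$, with $\Gamma\leq\Theta\leq\Lambda$, which has an explicit splitting built from $\Gamma$, virtually abelian groups, orbifold groups and free letters. It has two properties.
\begin{itemize}
\item Every element of $\Theta$ can be made arbitrarily short in $T$ by an automorphism of $\Theta$ that fixes $\Gamma$ (Section \ref{secshort}).
\item Every element of $\Lambda$ has a \emph{deformation} which is a limit of elements of $\Theta$, and deformations preserve all formulas of $\Lambda$, because they form a back-and-forth system (Section \ref{secdef}).
\end{itemize}
Now suppose that the shortest witness of a formula is much longer than the parameters, and let $s$ be its length. The second property and the induction hypothesis provide a witness in $\Theta$. The first property then gives a shorter witness, a contradiction. Once the induction is complete, $\Theta$ is elementary in $M$, and Theorem \ref{main} follows by multiplying one of its free letters by $t$.

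Several ingredients are borrowed. The tree $T$ is a version of the Bestvina--Paulin construction, and the shortening argument is due to Rips and Sela \cite{RS94}. Our test rays play the role of Merzlyakov's words \cite{Mer66} and of the test sequences of \cite{Sel03,AF22}. Approximating a tuple by generic points of simpler configurations is in the spirit of Sela's envelopes \cite{Sel09b}. The counting argument in Proposition \ref{fg} adapts an idea of Morse and Hedlund \cite{MH38}. The geometric results that we quote are collected in Section \ref{secprelim}.

\section{Preliminaries}\label{secprelim}

\subsection{Conventions}
Throughout, $G$ is acylindrically hyperbolic, $E=E(G)$ and $H=G\dot\ast_E$. Thus $E$ is normal in $H$ and $H/E=(G/E)\ast\langle t\rangle$.

The \emph{rank} of a formula is the depth to which its quantifiers are nested. For groups $A\leq A'$, we write $A\prec_m A'$ if the formulas of rank at most $m$ with parameters in $A$ have the same truth value in $A$ and $A'$. We write $A\prec A'$ if this holds for all $m$. The Tarski--Vaught test takes the following form. Suppose that every formula $\varphi(y)$ of rank at most $m$ with parameters in $A$, which is satisfied in $A'$ by some element, is satisfied in $A'$ by an element of $A$. Then $A\prec_{m+1}A'$.

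Two subtrees of a real tree \emph{overlap} if they share a non-degenerate arc.

\subsection{Standard paths}
In an arbitrary acylindrical action, finite subgroups larger than $E$ may fix long segments. Projection complexes allow us to avoid this.

\begin{prop}\label{paths}
There are a set $V$ with a transitive action of $H$, a vertex $v_0\in V$, and for all $x,y\in V$ a finite sequence $P(x,y)$ of distinct vertices going from $x$ to $y$, called a \emph{standard path}, with the following properties. The map $P$ is equivariant, $P(y,x)$ is the reverse of $P(x,y)$, and:
\begin{enumerate}
\item[(S1)] Subpaths of standard paths are standard. Conversely, a finite sequence of at least three vertices is a standard path if any three consecutive terms form one.
\item[(S2)] All but at most two vertices of $P(x,z)$ lie in $P(x,y)\cup P(y,z)$.
\item[(S3)] The group $E$ acts trivially on $V$, and an element fixing two distinct vertices lies in $E$. Some element $c\notin E$ fixes $v_0$.
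\item[(S4)] There are an integer $D\geq1$, a sequence $\rho=(\rho_i)_{i\geq0}$ whose finite subpaths are standard, and elements $g_n\in G$ centralising $E$, with $g_0=1$ and $g_nv_0=\rho_{nD}$, such that every element of $H$ which maps $3D+1$ consecutive vertices of $\rho$ into $\rho$ lies in $E$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 1.2]{Osi16} and \cite[Lemma 6.18]{DGO17}, $G$ acts acylindrically on a hyperbolic Cayley graph $X$ and contains a loxodromic element $c$ whose maximal virtually cyclic overgroup is $C=\langle c\rangle\times E$. The corresponding Cayley graph of $(G/E)\ast\langle t\rangle$ consists of copies of $X/E$ joined by separating edges, so it is hyperbolic. If $h\notin G$, all paths from the copy $X/E$ to its image under $h$ leave $X/E$ through the same vertex. So the set of points of $X/E$ moved at most $r$ by $h$ has diameter at most $2r$. Hence $c$ is a loxodromic WPD element for the action of $H$, with the same maximal virtually cyclic overgroup $C$. In particular, $C\cap hCh^{-1}$ is finite for $h\notin C$, and thus equal to $E$. Put $V=H/C$ and $v_0=C$. This gives (S3).

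The translates of a quasi-axis of $c$ are indexed by $V$, and their nearest point projections satisfy the projection axioms of \cite{BBF15}. By \cite[Theorem 4.1]{BBFS19}, the diameter of the union of the projections of $x$ and $z$ to $y$ can be changed by a bounded amount, equivariantly, into a number $d_y(x,z)$ satisfying the strong projection axioms. Fix a large constant $K$, and let $P(x,z)$ consist of $x$, $z$ and the other vertices $y$ with $d_y(x,z)>K$. The following is proved in \cite[Proposition 2.3, Lemma 2.4, Corollary 2.5 and Lemma 3.6]{BBFS19}.
\begin{itemize}
\item The set $P(x,z)$ is finite and has a natural total order. If $x'<y<z'$ in $P(x,z)$, then $d_y(x',z')=d_y(x,z)$. We call this number the \emph{angle} of the path at $y$.
\item If $x',z'\in P(x,z)$, then $P(x',z')$ is the segment between them.
\item If $x_0,\dots,x_k$ have distinct consecutive terms and $d_{x_i}(x_{i-1},x_{i+1})>K$ for $0<i<k$, then they occur in this order in $P(x_0,x_k)$.
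\item Property (S2) holds.
\end{itemize}
The second and third items give (S1).

For (S4), choose $b\in G\setminus C$ centralising $E$, and let $D$ be the number of edges of $P(v_0,bv_0)$. The numbers $f(n)=d_{v_0}(b^{-1}v_0,c^nbv_0)$ tend to infinity. Choose $n_1,n_2,\dots$ so that the $f(n_i)$ increase strictly and exceed $K$ and all the angles of $P(v_0,bv_0)$. Put $g_i=c^{n_1}b\cdots c^{n_i}b$. The paths $P(g_{i-1}v_0,g_iv_0)$ are translates of $P(v_0,bv_0)$. By the third item, their concatenation $\rho$ has standard subpaths. Its angle at $g_iv_0$ is $f(n_{i+1})$, and this value occurs nowhere else in $\rho$. A subpath with $3D+1$ vertices has two of the $g_iv_0$ in its interior. An element mapping this subpath into $\rho$ preserves angles, so it fixes these two vertices and lies in $E$.
\end{proof}

Let $\ell(x,y)$ be the number of edges of $P(x,y)$, and put $|h|=\ell(v_0,hv_0)$.

\subsection{Actions on real trees}
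A \emph{transverse covering} of a real tree is a family of non-degenerate subtrees, no two of which overlap, such that every arc is covered by finitely many of them. Its \emph{incidence tree}, a variant of the skeleton of \cite{Gui04}, has a vertex for each point and a vertex for each subtree of the family, and an edge $(x,Y)$ whenever $x\in Y$. This graph is connected by the covering condition. It has no cycle, because a concatenation of non-degenerate arcs in which consecutive arcs do not overlap is an arc.

We need three known results. In the first one, we consider finitely many isometries between non-degenerate closed subintervals (the \emph{bases}) of a compact interval $I$. Orbits are taken for the restrictions of these isometries, and of their inverses, to the interiors of the bases.

\begin{te}[Imanishi, see {\cite[Theorem 3.1]{GLP94}}]\label{imanishi}
Remove from $I$ the finite orbits that contain an endpoint of $I$ or of a base. What remains is a disjoint union of finitely many invariant sets, each of which is a finite union of open intervals. Each of these sets is either a \emph{family of finite orbits}, whose intervals are permuted by the isometries, or a \emph{minimal component}, in which every orbit is dense.
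\end{te}

An action of a group $Q$ on a real tree $Z$, with finite kernel $E$, is \emph{of Seifert type} if the action of $Q/E$ is dual to an arational measured foliation on a compact $2$-orbifold, possibly with boundary. In this case the point stabilisers other than $E$ are the conjugates of finitely many \emph{peripheral} subgroups. An action is \emph{axial} if it is an action on a line, with finitely generated image and dense orbits.

\begin{te}[Rips machine, {\cite[Theorem 5.1]{Gui08}}]\label{rips}
Let a finitely generated group act minimally and non-trivially on a real tree, with trivial arc stabilisers. Suppose that it has no non-trivial splitting over the trivial group relative to a given finite family of elliptic subgroups. Then the tree has an invariant transverse covering, such that the action on each member of its stabiliser is simplicial, axial or of Seifert type.
\end{te}

The last result is the orbifold step of the shortening argument. It is due to Rips and Sela \cite[\S5]{RS94}, and to Weidmann and Reinfeldt \cite[\S4.2.2]{WR19} in the presence of torsion and of a finite kernel.

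\begin{te}\label{orbifold}
Let $Q\curvearrowright Z$ be an action of Seifert type with finite kernel $E$, and let $p\in Z$. There is a sequence $\alpha_k\in\mathrm{Aut}(Q)$ such that $\alpha_k$ agrees on each peripheral subgroup with a conjugation by an element of $Q$, and $d(p,\alpha_k(q)p)\to0$ for every $q\in Q$.
\end{te}

The subgroup $E$ is characteristic in $Q$. After passing to a subsequence and replacing $\alpha_k$ with $\alpha_k\alpha_1^{-1}$, we may therefore assume that each $\alpha_k$ is the identity on $E$.

\section{The limiting tree}

\subsection{Construction}
Equip the three-sorted structure $(H,V,\Z)$ with all its relations and functions, and fix a $(2^{\aleph_0})^+$-saturated elementary extension of it. Denote its sorts by $M$, $V^*$ and $\Z^*$. Thus $H\prec M$, and Proposition \ref{paths} remains true in the extension, with paths whose lengths lie in $\N^*$. A condition is \emph{internal} if it is expressed by a formula of the extension, with parameters. By saturation, a set of at most $2^{\aleph_0}$ internal conditions on at most $2^{\aleph_0}$ unknowns has a solution as soon as each finite subset has one. In particular, an internal property of arbitrarily large standard integers holds for some infinite integer (\emph{overspill}).

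Fix an infinite $s\in\N^*$. We write $n=O(s)$ if $n/s$ is finite, and $n=o(s)$ if it is infinitesimal. By (S2), $\ell$ satisfies the triangle inequality up to an error of $2$. So
\[\Lambda=\{h\in M \mid |h|=O(s)\}\qquad\text{and}\qquad\Gamma=\{h\in M \mid |h|=o(s)\}\]
are subgroups, and $H\leq\Gamma\leq\Lambda$. On the set of $x\in V^*$ with $\ell(v_0,x)=O(s)$, the standard part of $\ell/s$ is a pseudo-metric. Let $(T,d)$ be the associated metric space, and $o$ the image of $v_0$. The group $\Lambda$ acts transitively on $T$, the stabiliser of $o$ is $\Gamma$, and $E$ acts trivially. We put $\norm h=d(o,ho)$. \emph{Translates} are always taken under $\Lambda$.

The centraliser of $E$ in $M$ has finite index, with coset representatives in $H$. Hence every point of $T$ can be written $ho$ with $h$ centralising $E$.

\begin{lemme}\label{exact}
The space $T$ is a real tree, and standard paths map onto its arcs. If the images of two standard paths contain a non-degenerate arc $J$, then the paths have a common subpath with image $J$.
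\end{lemme}

\begin{proof}
By (S1), standard paths map onto geodesics, and the intersection of two standard paths is a common subpath. With (S2), this shows that the standard paths joining three vertices form a tripod, up to a bounded number of vertices. So the Gromov product of $y$ and $z$ at $x$ is the length of the image of $P(x,y)\cap P(x,z)$. Thus $T$ is geodesic and $0$-hyperbolic.

For the last claim, choose subpaths $P(x,y)$ and $P(x',y')$ with image $J$, such that $\ell(x,x')$ and $\ell(y,y')$ are $o(s)$. Applying (S2) twice, we see that all but $o(s)$ vertices of $P(x,y)$ lie in $P(x',y')$. They form the required subpath.
\end{proof}

A product $u_1\cdots u_n$ in $\Lambda$ is \emph{reduced} if its norm is $\sum\norm{u_i}$. We then write it $u_1\circ\dots\circ u_n$. We call $u$ a \emph{prefix} of $u\circ v$.

\begin{lemme}\label{concat}
For $u,v\in\Lambda$, one of the products $u\cdot v$ and $u\cdot(cv)$ is reduced.
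\end{lemme}

\begin{proof}
Otherwise $c$ fixes a non-degenerate arc issuing from $o$. By Lemma \ref{exact} and (S1), it then fixes the first two vertices of a standard path starting at $v_0$. This contradicts (S3).
\end{proof}

\subsection{Periodic arcs and test rays}
A non-degenerate arc is \emph{periodic} if its pointwise stabiliser in $\Lambda$ is larger than $E$.

\begin{lemme}\label{periodic}\leavevmode
\begin{enumerate}
\item Identify a non-degenerate arc $I$ with $[0,\lambda]$. Suppose that for arbitrarily small $\tau>0$, some element of $\Lambda$ translates $[0,\lambda-\tau]$ onto $[\tau,\lambda]$. Then $I$ is periodic.
\item Every periodic arc lies in a line $Y$, called a \emph{periodic line}, with the following properties. All non-degenerate arcs of $Y$ are periodic, and $Y$ overlaps none of its other translates. For $x\in Y$, the stabiliser $Q$ of $Y$ is a semidirect product $A\rtimes Q_x$, where $A\cong\mathbb R$ acts simply transitively on $Y$ by translations, and $Q_x$ acts on $A$ by $\pm1$.
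\end{enumerate}
\end{lemme}

\begin{proof}
(1) Let $p_0,\dots,p_n$ be a standard path with image $I$. By Lemma \ref{exact}, for every standard $k$ there are $h\in M$ and $0<j\leq s/k$ such that $hp_i=p_{i+j}$ whenever $s/k\leq i\leq n-s/k$. By overspill, this holds for some infinite $k$. The corresponding $h$ lies in $\Lambda\setminus E$ and fixes $I$.

(2) Let $a\notin E$ fix a non-degenerate arc $I$. By Lemma \ref{exact}, $a$ shifts a standard path with image $I$ along itself by some $j=o(s)$, and $j\neq0$ by (S3). By (S1), the images of this path under the powers $a^n$, $n\in\Z^*$, form a bi-infinite path $\mathbb L$ whose subpaths are standard. Its vertices at distance $O(s)$ from $v_0$ define a line $Y\supset I$, which is fixed by $a$.

If $hY$ overlaps $Y$, then $h\mathbb L$ and $\mathbb L$ share a subpath much longer than $|j|$. On this subpath $hah^{-1}$ agrees with $a$ or $a^{-1}$. By (S3) they agree on all of $V^*$, so $h\mathbb L=\mathbb L$. Hence $Q$ is the intersection of $\Lambda$ with the stabiliser $\hat Q$ of $\mathbb L$ in $M$.

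The group $\hat Q$ is internal and acts on $\mathbb L$ with kernel $E$. Let $a_0\in\hat Q$ be a shift by the least possible positive amount. Its powers, with exponents in $\Z^*$, form a subgroup of index at most $2|E|$. So the powers of $a_1=a_0^{(2|E|)!}$ form a normal subgroup, and every element of $\hat Q$ conjugates $a_1$ to $a_1^{\pm1}$. The shift $j_1$ of $a_1$ is $o(s)$.

Let $W$ be the set of $n\in\Z^*$ that are divisible by every standard positive integer and satisfy $nj_1=O(s)$. This is a $\mathbb Q$-vector space. The linear map $W\to\mathbb R$ sending $n$ to the standard part of $nj_1/s$ is onto, because by overspill there is an infinite $\nu$ with $\nu!\,j_1=o(s)$. Choose a complement $W'$ of its kernel, and put $A=\{a_1^n\mid n\in W'\}$.
\end{proof}

For $k\in\N^*$, put $n_k=ks^2$. The \emph{test ray} $R_k$ is the image in $T$ of the vertices $g_{n_k}^{-1}\rho_{n_kD+i}$, where $i\geq 0$ and $i=O(s)$. It issues from $o$. There are uncountably many indices $k$.

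\begin{lemme}\label{rays}
If $hR_k$ overlaps $R_{k'}$, then $k=k'$ and $h\in E$. Consequently, for a given arc $I$, only countably many test rays have a translate that overlaps $I$.
\end{lemme}

\begin{proof}
By Lemma \ref{exact}, $g_{n_{k'}}hg_{n_k}^{-1}$ maps infinitely many consecutive vertices of $\rho$ into $\rho$. By (S4) it lies in $E$, so it fixes these vertices. The parts of $\rho$ that define different rays are disjoint, so $k=k'$, and then $h\in E$. The second claim follows, since translates of different rays meet $I$ in non-overlapping arcs.
\end{proof}

\subsection{Convex subgroups}
A \emph{language} is a subset $\Sigma\subset\Lambda$ that contains $\Gamma$, is closed under inversion, and contains $u$ and $v$ whenever it contains $u\circ v$. Note that $\Gamma\Sigma\Gamma=\Sigma$. A \emph{convex subgroup} is a subgroup which is also a language. If $N$ is convex, then $No$ is a subtree, and
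\begin{equation}\label{closed}
\text{every $h\in\Lambda$ such that $hNo\cap No\neq\varnothing$ lies in $N$.}
\end{equation}
For $\Omega\subset\Lambda$, let $\Sigma(\Omega)$ be the smallest language containing $\Omega$, and let $N(\Omega)$ be the subgroup that it generates. The elements of $\Sigma(w)$ are the \emph{factors} of $w$. They are the elements $u$ such that $[o,uo]$ is a translate of a subarc of $[o,wo]$.

A \emph{coding} of a language $\Sigma$ is a map $\theta\colon\Sigma\to\Lambda$ that is the identity on $\Gamma$, preserves norms, commutes with inversion, and satisfies $\theta(u\circ v)=\theta(u)\theta(v)$ whenever $u\circ v\in\Sigma$.

\begin{lemme}\label{coding}
Let $\Sigma$ be a language and $N=\langle\Sigma\rangle$. Then $N$ is convex, and each of its elements is a reduced product of elements of $\Sigma$. Every coding $\theta$ of $\Sigma$ extends to a homomorphism $N\to\Lambda$ that does not increase norms, and its image is convex. If $\theta$ is injective on $\Sigma$, the extension preserves norms and is injective.
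\end{lemme}

\begin{proof}
The set $N'$ of reduced products of elements of $\Sigma$ is a language. Given $g,h\in N'$, choose $m\in\Lambda$ such that $mo$ is the centre of the tripod spanned by $o$, $g^{-1}o$ and $ho$. Then $g=p\circ m^{-1}$, $h=m\circ q$ and $gh=p\circ q$, for some $p,q\in N'$. Hence $N'=N$.

Two reduced factorisations of an element have a common refinement, obtained by ordering their partial products by norm. So the formula $\theta(u_1\circ\dots\circ u_n)=\theta(u_1)\cdots\theta(u_n)$ defines a map on $N$, which does not increase norms. With the notation above, $\theta(g)\theta(h)=\theta(p)\theta(q)=\theta(gh)$.

Two prefixes of an element that have the same norm differ by an element of $\Gamma$. So for $u\in\Sigma$, the prefixes of $\theta(u)$ are the images of the prefixes of $u$. Hence $\theta(\Sigma)$ is a language, and $\theta(N)$ is convex.

Suppose that $\theta$ is injective on $\Sigma$, and let $u,v\in\Sigma$ have a reduced product. Then $u^{-1}$ and $v$ have no common prefix of positive norm, so neither do $\theta(u)^{-1}$ and $\theta(v)$. Thus $\theta(u)\theta(v)$ is reduced. A product of elements of positive norm is reduced as soon as any two consecutive terms have a reduced product. So the extension preserves norms. Its kernel lies in $\Gamma$, hence is trivial.
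\end{proof}

By Lemma \ref{concat}, the elements of a finite set $\Omega$ are factors of a single element $w$ with $N(w)=N(\Omega)$.

\section{Recurrent arcs}

\subsection{The subgroup $\Lambda_0$}
A \emph{germ} of an arc $I$ is a point of $I$ together with a direction at this point which leads into $I$. Let $S\subset\Lambda$ be finite and symmetric. An \emph{$S$-move} replaces a germ, or a subarc, of $I$ with its image under an element of $S$, provided that this image is again a germ, or a subarc, of $I$.

\begin{de}
A non-degenerate arc $I$ is \emph{recurrent} if there is a finite symmetric set $S\subset \Lambda$ such that the orbit of every germ of $I$ under $S$-moves has its base points dense in $I$. We put $\Lambda_0=N(\{h\in\Lambda\mid [o,ho]\text{ is recurrent}\})$.
\end{de}

\begin{lemme}\label{recurrent}\leavevmode
\begin{enumerate}
\item A recurrent arc is covered by finitely many translates of any of its non-degenerate subarcs.
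\item Periodic arcs are recurrent. No recurrent arc overlaps a translate of a test ray.
\item If $\alpha\colon N\to N'$ is a norm-preserving isomorphism between convex subgroups, equal to the identity on $\Gamma$, then $\alpha(N\cap\Lambda_0)=N'\cap\Lambda_0$.
\end{enumerate}
\end{lemme}

\begin{proof}
(1) Each germ can be moved into the interior of the given subarc. The claim follows by compactness.

(2) On a periodic arc of length $\lambda$, take the translations by $\tau$ and $\tau-\lambda$ given by Lemma \ref{periodic}, where $\tau/\lambda\in(0,1)$ is irrational. They act on germs as an irrational rotation. Next, if $J$ is a non-degenerate subarc of a recurrent arc, then by (1) a translate of the first half of $J$ overlaps its second half. By Lemma \ref{rays}, this cannot happen in a test ray.

(3) The map $\alpha$ induces an equivariant isometry $No\to N'o$. An element of $N\cap\Lambda_0$ outside $\Gamma$ is a reduced product of elements $u\in N$ of positive norm, each of which is a factor of some $r$ with $[o,ro]$ recurrent. By (1), $r\in N$. By \eqref{closed}, the elements used in the moves of $[o,ro]$ lie in $N$. So $[o,\alpha(r)o]$ is recurrent, and $\alpha(u)\in\Lambda_0$. The other inclusion follows by symmetry.
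\end{proof}

Outside $\Lambda_0$, a finite set of overlaps only permutes finitely many subarcs.

\begin{lemme}\label{cells}
Let $I$ be a non-degenerate arc, let $S\subset\Lambda$ be finite and symmetric, and let $F\subset I$ be finite. There is a finite family of non-overlapping, non-degenerate subarcs of $I$, called \emph{cells}, with the following properties.
\begin{enumerate}
\item No cell has a point of $F$ in its interior.
\item If $J$ is a cell and $h\in S$, then either $hJ$ is a cell or $hJ$ does not overlap $I$.
\item No sequence of $S$-moves takes a cell to itself and reverses its orientation.
\item If $[xo,yo]\subset I$ overlaps no cell, where $x,y\in\Lambda$, then $x^{-1}y\in\Lambda_0$.
\end{enumerate}
\end{lemme}

\begin{proof}
Apply Theorem \ref{imanishi} to the restrictions of the elements $h\in S$ to those arcs $I\cap h^{-1}I$ that are non-degenerate. The closures of the intervals of the families of finite orbits satisfy (2). Cut them along the orbits of the points of $F$ that they contain in their interiors, and then cut each resulting arc at its midpoint. The halves are the cells, and they satisfy (1) and (2). A sequence of moves that reversed a half would also reverse the arc it was cut from, and would thus exchange its two halves. This proves (3).

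For (4), it is enough to show that each interval of a minimal component $U$ lies in a translate of a recurrent arc. A germ leading into $U$ has an infinite orbit, since otherwise the nearby points would have finite orbits. So its orbit contains a germ based at a point of $U$, and is therefore dense in $U$. By Lemma \ref{concat}, we can translate the closures of the intervals of $U$ and place them end to end, forming an arc $I'$. The $S$-moves become moves of $I'$ by finitely many elements of $\Lambda$. Hence $I'$ is recurrent.
\end{proof}

\subsection{A finiteness property}

\begin{prop}\label{fg}
Let $I$ be a recurrent arc with no periodic subarc. The subgroup $L$ generated by all $h\in\Lambda$ such that $hI$ overlaps $I$ is finitely generated.
\end{prop}

\begin{proof}
Identify $I$ with $[0,\lambda]$. An \emph{$\varepsilon$-segment} is an oriented subarc of $I$ of length $\varepsilon$. The $\varepsilon$-segments are parametrised by two copies of $[0,\lambda-\varepsilon]$, and each element of $\Lambda$ induces a partially defined map on them that preserves Lebesgue measure. For a countable group $L'$ with $E\leq L'\leq L$, let $\mu(L',\varepsilon)$ be the supremum of the measures of the Borel sets of pairwise $L'$-inequivalent $\varepsilon$-segments.

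We use the following observation. If the members of a Borel set $\mathcal D$ are pairwise $L'$-inequivalent, and each is $L'$-equivalent to a member of a Borel set $\mathcal B$, then the measure of $\mathcal D$ is at most that of $\mathcal B$. Indeed, $\mathcal D$ can be cut into countably many Borel parts that $L'$ moves to disjoint subsets of $\mathcal B$.

\smallskip
\textbf{Step 1: an upper bound.} Let $S$ be a set as in the definition of recurrence. We may assume that $hI$ overlaps $I$ for all $h\in S$. Let $L_0=\langle S,E\rangle$, and let $F$ be the set of endpoints of $I$ and of the arcs $I\cap h^{-1}I$, for $h\in S$. Given an $\varepsilon$-segment, some sequence of $S$-moves brings a germ at its midpoint to a distance less than $\varepsilon/2$ from an end of $I$. These moves cannot all apply to the whole segment. But as long as the segment avoids $F$, a move that applies to the germ applies to the segment. So every $\varepsilon$-segment is $L_0$-equivalent to one that meets $F$, and
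\[\mu(L_0,\varepsilon)\leq 2|F|\varepsilon .\]

\textbf{Step 2: a lower bound.} Let $J\subset I$ be non-degenerate. We claim that for all small $\varepsilon$, there is a Borel set $\mathcal A$ of measure $\varepsilon/10$ of $\varepsilon$-segments contained in $J$ that are pairwise $\Lambda$-inequivalent.

Suppose that this fails for a small $\varepsilon$. Whenever $[a,a+2\varepsilon]\subset J$, two of the positively oriented segments starting in $[a,a+\varepsilon/10]$ are equivalent. So some $u_a\in\Lambda$ translates $[a+\varepsilon/10,a+\varepsilon]$ by an amount in $(0,\varepsilon/10]$. It is hyperbolic in $T$, and its axis contains this arc. If $a'=a+\varepsilon/10$, then $u_au_{a'}$ and $u_{a'}u_a$ agree on $[a+\varepsilon/5,a+4\varepsilon/5]$, which is not periodic. So $u_a$ and $u_{a'}$ commute modulo $E$, and have the same axis. Consequently, a single element translates along the middle third of $J$ by a positive amount at most $\varepsilon/10$. By Lemma \ref{periodic}(1), this cannot happen for arbitrarily small $\varepsilon$.

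\smallskip
\textbf{Step 3: adding a generator.} Suppose that $h\notin L'$ and that $hI$ overlaps $I$. Put $L''=\langle L',h\rangle$, and let $\mathcal A$ be given by Step 2 for $J=I\cap h^{-1}I$. Let $\mathcal D$ be a Borel set of pairwise $L''$-inequivalent segments. Remove from $\mathcal D$ the segments that are $L''$-equivalent to a member of $\mathcal A$, and add $\mathcal A$. The resulting set $\mathcal D'$ still consists of pairwise $L''$-inequivalent segments, and by the observation its measure is at least that of $\mathcal D$. For $\sigma\in\mathcal A$, the segments $\sigma$ and $h\sigma$ are not $L'$-equivalent, since the pointwise stabiliser of $\sigma$ is $E\leq L'$. So $h\mathcal A$ is disjoint from $\mathcal D'$, and the members of $\mathcal D'\cup h\mathcal A$ are pairwise $L'$-inequivalent. Thus, for all small $\varepsilon$,
\[\mu(L'',\varepsilon)\leq\mu(L',\varepsilon)-\varepsilon/10 .\]
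Starting from $L_0$, we can therefore add a new generator at most $20|F|$ times.
\end{proof}

\subsection{The subgroup $\Theta$}
Call two recurrent arcs equivalent if one overlaps a translate of the other. By Lemma \ref{recurrent}(1), this is an equivalence relation. We attach a subtree $Y$ to each class.

If the class contains a periodic arc, let $Y$ be a periodic line containing that arc. Otherwise, choose an arc $I$ in the class. It has no periodic subarc. Let $L$ be the group of Proposition \ref{fg}, and put $Y=LI$. This is a subtree, and each of its arcs is covered by finitely many $L$-translates of $I$. So $Y$ contains no periodic arc, and if $hY$ overlaps $Y$ then $h\in L$. In particular, $L$ is the stabiliser of $Y$. We call such a subtree \emph{aperiodic}.

A \emph{piece} is a translate of one of these subtrees $Y$, or of a test ray. By Lemmas \ref{periodic}, \ref{rays} and \ref{recurrent}, distinct pieces do not overlap. We define
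\[\Theta=N\big(\Lambda_0\cup\{u\in\Lambda\mid uo\text{ lies on a test ray}\}\big).\]
Equivalently, $h\in\Theta$ if and only if $[o,ho]$ is covered by finitely many pieces. So the pieces contained in $\Theta o$ form a transverse covering of $\Theta o$. By \eqref{closed}, their stabilisers lie in $\Theta$, and two of them are translates of each other if and only if they lie in the same $\Theta$-orbit.

\section{The shortening argument}\label{secshort}

\subsection{A splitting of $\Theta$}

\begin{lemme}\label{splitL}
Let $Y$ be an aperiodic piece, with stabiliser $L$. Then $L$ acts on a simplicial tree with three kinds of vertices:
\begin{itemize}
\item one vertex with stabiliser $L_x$ for each $x\in Y$ such that $L_x\neq E$;
\item \emph{Seifert vertices}, whose stabiliser $Q$ has an action of Seifert type, with kernel $E$, on a subtree $Z\subset Y$;
\item vertices with stabiliser $E$.
\end{itemize}
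A Seifert vertex is joined to the vertex $x$ by an edge with stabiliser $Q_x$, for each $x\in Z$ such that $Q_x\neq E$. All other edges have stabiliser $E$.
\end{lemme}

\begin{proof}
The group $\bar L=L/E$ is finitely generated and acts on $Y$ with trivial arc stabilisers. For a finite family $\mathcal H$ of finitely generated elliptic subgroups, consider the Grushko decomposition $\bar L=L_1\ast\dots\ast L_p\ast F_r$ relative to $\mathcal H$. Choose $\mathcal H$ so that $(r,p)$ is lexicographically minimal. When $\mathcal H$ is enlarged, each new factor is a free product of conjugates of old factors and of a free group. By minimality, the factors do not change. So every finitely generated elliptic subgroup is conjugate into some $L_i$. A non-trivial subgroup fixes at most one vertex of the Bass--Serre tree of the decomposition. Hence every non-trivial point stabiliser $\bar L_x$ fixes exactly one vertex of this tree.

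If $L_i$ fixes a point of $Y$, it is therefore the full stabiliser of that point. Otherwise, we apply Theorem \ref{rips} to its minimal subtree $Y_i\subset Y$. A simplicial member of the resulting covering would give a free splitting of $L_i$ relative to its elliptic subgroups, which is excluded. An axial member would contain a periodic arc, by Lemma \ref{periodic}(1). So all members are of Seifert type. We replace the vertex $L_i$ with the incidence tree of this covering, and attach the edges of the Grushko decomposition to it in any equivariant way.

A non-trivial $\bar L_x$ contained in $L_i$ fixes only one point of $Y$, so $x\in Y_i$. Conversely, for $x\in Y_i$, the group $(L_i)_x$ is either trivial or equal to $\bar L_x$. The tree so obtained has the required properties.
\end{proof}

\begin{prop}\label{presentation}
The group $\Theta$ is obtained from $\Gamma$ by adding the following generators and relations.
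\begin{enumerate}
\item A family of subgroups $Q$, each preserving a subtree $Z_Q\ni o$. Either $Z_Q$ is a periodic line and $Q$ is its stabiliser, or the action on $Z_Q$ is of Seifert type with kernel $E$, and $Q_o=E$. The subgroup $Q_o$ is identified with its copy in $\Gamma$.
\item For each $Q$ of Seifert type, elements $\tau_x$ with $\tau_xo=x$, where $x$ runs over representatives of the orbits of points of $Z_Q$ with $Q_x\neq E$. For $q\in Q_x$, the word $\tau_x^{-1}q\tau_x$ is identified with the element of $\Gamma$ that it represents.
\item A set $B$, with the relations saying that its elements centralise $E$.
\end{enumerate}
Moreover, choose for each point $x\neq o$ of each test ray an element $u$ centralising $E$ such that $uo=x$. Then $B$ can be chosen to contain all these elements.
\end{prop}

\begin{proof}
Let $\Theta$ act on the incidence tree of the covering of $\Theta o$ by pieces. The points of $\Theta o$ form a single orbit of vertices, with stabiliser $\Gamma$.

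Replace each aperiodic piece $Y$, equivariantly, with the tree of Lemma \ref{splitL}. An edge $(x,Y)$ with $L_x\neq E$ is attached to the vertex $x$ of that tree. The edges with $L_x=E$ may be attached anywhere. Since $L$ is countable and each element of $L\setminus E$ fixes at most one point of $Y$, every Seifert subtree $Z$ meets uncountably many $L$-orbits of points with $L_x=E$. So we can arrange that, for each orbit of Seifert vertices $Z$, one orbit of edges $(x,Y)$ with $x\in Z$ and $L_x=E$ is attached to $Z$. Call these edges \emph{distinguished}. Finally, collapse the edges $(x,Y)$ with $L_x\neq E$. This merges each vertex of the first kind in Lemma \ref{splitL} with the point $x$ of $\Theta o$, whose stabiliser is unchanged.

The quotient graph of groups has one vertex $\Gamma$. Each periodic line is joined to it by a single edge. Each Seifert vertex is joined to it by a distinguished edge, and by one edge for each orbit of points with $Q_x\neq E$. All remaining vertex groups and edge groups are $E$. Choose a maximal subtree that contains the edges of the periodic lines, the distinguished edges and the edges $(o,R_k)$, and lift it at $o$. Bass--Serre theory gives the stated presentation, where $B$ is the set of stable letters of the remaining edges with group $E$. The stable letter of an edge $(x,R_k)$ may be any element sending $o$ to $x$. The other elements of $B$ can be multiplied by elements of $\Gamma$ so as to centralise $E$.
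\end{proof}

\subsection{Shortening automorphisms}

\begin{prop}\label{shorten}
For every $y\in\Theta$ and every $\eta>0$, there is an automorphism $\alpha$ of $\Theta$ which fixes $\Gamma$ pointwise and satisfies $\norm{\alpha(y)}<\eta$.
\end{prop}

\begin{proof}
Write $y$ as a word in the generators of Proposition \ref{presentation}. Elements of $\Gamma$ have norm $0$, so it is enough to make finitely many of the other generators arbitrarily short. We may define $\alpha$ separately on $B$, and on each $Q$ together with its elements $\tau_x$.

The set $B$ contains infinitely many elements of norm less than any given positive number. So on $B$ we use a permutation.

If $Q=A\rtimes Q_o$ is the stabiliser of a periodic line, we fix $Q_o$ and multiply $A\cong\mathbb R$ by a small positive number. This multiplies all norms in $Q$ by that number.

If $Q$ is of Seifert type, take the automorphisms $\alpha_k$ of Theorem \ref{orbifold} for $p=o$, chosen to be the identity on $E=Q_o$. Let $c_{k,x}\in Q$ be such that $\alpha_k$ is the conjugation by $c_{k,x}$ on $Q_x$. Sending $q\in Q$ to $\alpha_k(q)$ and $\tau_x$ to $c_{k,x}\tau_x$ respects the relations and is invertible. We have $\norm{\alpha_k(q)}\to0$ for every $q\in Q$. If $q\in Q_x\setminus E$, then $c_{k,x}x$ is the only fixed point of $\alpha_k(q)$ in $Z_Q$. Hence
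\[\norm{c_{k,x}\tau_x}=d(o,c_{k,x}x)=\tfrac12\norm{\alpha_k(q)}\longrightarrow0 .\qedhere\]
\end{proof}

\section{Deformations}\label{secdef}

\begin{de}
A \emph{deformation} is a norm-preserving isomorphism $\alpha\colon N(z)\to N(z')$, where $z,z'\in\Lambda$, which is the identity on $N(z)\cap\Lambda_0$. In particular, it is the identity on $\Gamma$.
\end{de}

By Lemma \ref{recurrent}(3), the inverse of a deformation is a deformation. By the same lemma, $\alpha$ and the identity of $\Lambda_0$ define an injective coding of the language $N(z)\cup\Lambda_0$. So, by Lemma \ref{coding}, $\alpha$ extends to a norm-preserving isomorphism
\[\alpha^+\colon N^+=N(\{z\}\cup\Lambda_0)\longrightarrow N(\{z'\}\cup\Lambda_0)\]
which is the identity on $\Lambda_0$.

\begin{prop}\label{extend}
Let $\alpha\colon N(z)\to N(z')$ be a deformation, and let $y\in\Lambda$.
\begin{enumerate}
\item The map $\alpha$ extends to a deformation $\beta$ defined on $N(\{z,y\})$.
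\item Suppose that $z\in\Theta$ and that $\alpha$ is the identity. Let $\chi$ be an internal condition satisfied by every element of $\Theta$. Then $\beta$ can be chosen so that $\beta(y)$ satisfies $\chi$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $w$ with $N(w)=N(\{z,y\})$, having $y$ as a factor. We may assume that $\lambda=\norm w$ is positive. Identify $I=[o,wo]$ with $[0,\lambda]$. For $a\in I$, choose $w_a$ centralising $E$ such that $w_ao=a$, with $w_0=1$. Put $w_{a,b}=w_a^{-1}w_b$. The factors of $w$ are the elements $\gamma w_{a,b}\gamma'$ with $\gamma,\gamma'\in\Gamma$. In particular, $y=\gamma_1w_{a_1,b_1}\gamma_2$ for some $\gamma_1,\gamma_2\in\Gamma$ and $a_1,b_1\in I$.

\smallskip
\textbf{Step 1: a system of conditions.} We look for elements $x_a\in M$, for $a\in I$, which will be the images of the $w_a$. Write $x_{a,b}=x_a^{-1}x_b$.

Call $(a,b,a',b')$ \emph{unmatched} if $|a-b|=|a'-b'|>0$ and $w_{a,b}\notin\Gamma w_{a',b'}\Gamma$. For such a quadruple, saturation gives a rational number $\eta$, with $0<\eta<|a-b|/4$, such that $w_{a,b}\neq\gamma w_{a',b'}\gamma'$ for all $\gamma,\gamma'\in M$ with $|\gamma|,|\gamma'|\leq2\eta s$. We fix one such $\eta$ for each unmatched quadruple. The conditions are the following.
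\begin{enumerate}
\item[(C1)] $x_0=1$, each $x_a$ centralises $E$, and $\norm{x_{a,b}}=|a-b|$.
\item[(C2)] If $w_{a,b}\in N^+$, then $x_{a,b}=\alpha^+(w_{a,b})$.
\item[(C3)] If $w_{a,b}\notin N^+$ and $w_{a,b}=\gamma w_{a',b'}\gamma'$ with $\gamma,\gamma'\in\Gamma$, then $x_{a,b}=\gamma x_{a',b'}\gamma'$.
\item[(C4)] If $(a,b,a',b')$ is unmatched, then $x_{a,b}\neq\gamma x_{a',b'}\gamma'$ for all $\gamma,\gamma'\in M$ with $|\gamma|,|\gamma'|\leq\eta s$.
\item[(C5)] In case (2), the element $\gamma_1x_{a_1,b_1}\gamma_2$ satisfies $\chi$.
\end{enumerate}
Each equality of norms in (C1) amounts to countably many internal conditions. In (C3), the arc $[a,b]$ is not periodic, since $\Lambda_0\leq N^+$. So each quadruple gives at most $|E|$ pairs $(\gamma,\gamma')$. Altogether we have at most $2^{\aleph_0}$ internal conditions.

\smallskip
\textbf{Step 2: a solution gives $\beta$.} By (C2) and (C3), the formula $\theta(\gamma w_{a,b}\gamma')=\gamma x_{a,b}\gamma'$ defines a map on $\Sigma(w)$. By (C1) it is a coding, and its image is $\Sigma(x_\lambda)$.

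We check that $\theta$ is injective. Let $\theta(u)=\theta(v)$, where $u$ and $v$ have positive norm. We may assume that $v=w_{a,b}$ with $a<b$. By (C4), $u=\gamma v\gamma'$ for some $\gamma,\gamma'\in\Gamma$. If $v\in N^+$, then $u=v$ by (C2). Assume that $v\notin N^+$. We have $\gamma x_{a,b}\gamma'=x_{a,b}$, so $\gamma$ fixes the arc $[o,x_{a,b}o]$.

If $\gamma\notin E$, this arc is periodic. By Lemma \ref{periodic}(2), $x_{a,b-\tau}\in\Gamma x_{a+\tau,b}\Gamma$ for all $\tau\in(0,b-a)$. By (C4), the same holds with $w$ in place of $x$. Then $[a,b]$ is periodic by Lemma \ref{periodic}(1), contrary to $v\notin N^+$. So $\gamma\in E$. Since $x_{a,b}$ and $v$ centralise $E$, we get $\gamma'=\gamma^{-1}$ and $u=v$.

By Lemma \ref{coding}, $\theta$ extends to a norm-preserving isomorphism $\beta\colon N(w)\to N(x_\lambda)$. An element of $N(w)\cap N^+$ is a reduced product of factors of $w$, and these factors lie in $N^+$. So $\beta$ agrees with $\alpha^+$ on $N(w)\cap N^+$. Hence $\beta$ is a deformation extending $\alpha$. In case (2), $\beta(y)$ satisfies $\chi$ by (C5).

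\smallskip
\textbf{Step 3: a candidate solution of a finite subsystem.} By saturation, it remains to solve any finite subsystem. Let $F\subset I$ be a finite set containing $0$ and all the points that occur in the subsystem. For each instance of (C3) in the subsystem, the element $w_a\gamma w_{a'}^{-1}$ sends $a'$ to $a$ and $b'$ to $b$. Let $S$ consist of these elements and their inverses, and apply Lemma \ref{cells}.

Call a cell $[a,b]$ \emph{free} if $w_{a,b}\notin N^+$. Moves take free cells to free cells, and free cells are not periodic. Call \emph{gaps} the closures of the components of the complement of the free cells. If $a$ and $b$ lie in the same gap, then $w_{a,b}\in N^+$ by Lemma \ref{cells}(4), and we put $x_{a,b}=\alpha^+(w_{a,b})$.

For each orbit of free cells under $S$-moves, choose a representative $[a,b]$, with $a<b$, and a test ray. By Lemma \ref{rays}, we can take different rays for different orbits, such that no translate of these rays overlaps $[o,z'o]$. Let $u$ be an element centralising $E$ such that $uo$ is the point of the chosen ray at distance $b-a$ from $o$. If a sequence of moves, with product $h$, applies to $[a,b]$, then
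\[w_{ha,hb}=\gamma w_{a,b}\gamma',\qquad\text{where}\quad\gamma=w_{ha}^{-1}hw_a\in\Gamma,\quad\gamma'=w_b^{-1}h^{-1}w_{hb}\in\Gamma .\]
We put $x_{ha,hb}=\gamma u\gamma'$. By Lemma \ref{cells}(3), and since $[a,b]$ is not periodic, the image cell determines $h$ up to an element of $E$. As $u$ centralises $E$, the element $x_{ha,hb}$ depends only on that cell. It centralises $E$, because $w_{ha,hb}$ and $w_{a,b}$ do.

Starting from $x_0=1$ and multiplying these elements along $I$, we obtain $x_a$ for every $a$ that is not interior to a free cell. In particular, $x_a$ is defined for all $a\in F$, and it centralises $E$.

\smallskip
\textbf{Step 4: checking the conditions.} If $a,b\in F$ are distinct and $w_{a,b}\in N^+$, then $[a,b]$ contains no free cell, so it lies in a gap. This gives (C2). In case (2), all the $x_a$ lie in $\Theta$, which gives (C5).

Consider an instance of (C3), and let $h=w_a\gamma w_{a'}^{-1}\in S$. Subdivide $[a',b']$ at the endpoints of the free cells. By Lemma \ref{cells}, $h$ carries this subdivision to the corresponding subdivision of $[a,b]$. For a subdivision point $p$, put $\gamma_p=w_{hp}^{-1}hw_p\in\Gamma$. For consecutive subdivision points $p$ and $q$, we have $w_{hp,hq}=\gamma_pw_{p,q}\gamma_q^{-1}$. The same identity holds with $x$ in place of $w$. In a gap this is because $\alpha^+$ is a homomorphism fixing $\Gamma$, and on a free cell it is true by construction. Multiplying these identities, we get $x_{a,b}=\gamma_{a'}x_{a',b'}\gamma_{b'}^{-1}=\gamma x_{a',b'}\gamma'$.

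For (C1) and (C4), we construct a map in the opposite direction. Let $N'$ be the convex subgroup generated by $\alpha^+(N^+)$ and the factors of the finitely many elements $u$. By the choice of the rays and Lemma \ref{recurrent}(2), any two of the languages $\alpha^+(N^+)$ and $\Sigma(u)$ meet only in $\Gamma$. Let $u$ correspond to the cell $[a,b]$. For $p\in[0,b-a]$, choose a prefix $u_p$ of $u$ of norm $p$ that centralises $E$, with $u_0=1$ and $u_{b-a}=u$. By Lemma \ref{rays}, a factor of $u$ of positive norm can be written $\gamma u_p^{-1}u_q\gamma'$, uniquely up to moving an element of $E$ from $\gamma$ to $\gamma'$. We send this factor to $\gamma w_{a+p,a+q}\gamma'$. On $\alpha^+(N^+)$ we use $(\alpha^+)^{-1}$. This defines a coding of the union of these languages. By Lemma \ref{coding}, it extends to a homomorphism
\[\pi\colon N'\longrightarrow\Lambda\]
which fixes $\Gamma$ and does not increase norms. By construction, $\pi(x_a)=w_a$ whenever $x_a$ is defined.

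The triangle inequality gives $\norm{x_{a,b}}\leq|a-b|$, and applying $\pi$ gives the opposite inequality. This proves (C1).

Finally, suppose that an instance of (C4) fails, so that $x_{a,b}=\gamma x_{a',b'}\gamma'$ with $\norm\gamma,\norm{\gamma'}\leq\eta$. The arcs $[o,x_{a,b}o]$ and $\gamma[o,x_{a',b'}o]$ have length greater than $4\eta$, and their corresponding endpoints are at distance at most $\eta$. So they intersect. By \eqref{closed}, $\gamma\in N'$, and hence $\gamma'\in N'$. Applying $\pi$, we obtain $w_{a,b}=\pi(\gamma)w_{a',b'}\pi(\gamma')$, where $\pi(\gamma)$ and $\pi(\gamma')$ have norm at most $\eta$. This contradicts the choice of $\eta$.
\end{proof}

\begin{co}\label{backforth}
Let $\alpha$ be a deformation and let $\mathbf h$ be a tuple in its domain. For every formula $\varphi$, we have $\Lambda\models\varphi(\mathbf h)$ if and only if $\Lambda\models\varphi(\alpha(\mathbf h))$.
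\end{co}

\begin{proof}
We argue by induction on $\varphi$, for all deformations at once. Atomic formulas are preserved because $\alpha$ is an injective homomorphism. For an existential quantifier, use Proposition \ref{extend}(1) to extend $\alpha$, or $\alpha^{-1}$, to a witness.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{retract}}

We now let the scale vary, keeping $M$ fixed. We write $\Gamma_s$, $\Theta_s$ and $\Lambda_s$ for the groups associated with $s$.

\begin{te}\label{key}
For every infinite $s\in\N^*$, we have $\Theta_s\prec\Lambda_s\prec M$.
\end{te}

\begin{proof}
We prove by induction on $m$ that $\Lambda_s\prec_mM$ for all infinite $s$. This is clear for $m=0$. Assume that it holds for $m$. For a formula $\varphi(y)$ of rank at most $m$, the word \emph{solution} refers to truth in $M$. For parameters and elements in $\Lambda_s$, this is the same as truth in $\Lambda_s$.

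\smallskip
\textbf{Claim.} \emph{If $\varphi(y)$ has rank at most $m$, has its parameters in $\Theta_s$, and has a solution in $\Lambda_s$, then it has a solution in $\Theta_s$.}

Let $y\in\Lambda_s$ be a solution, and choose $z\in\Theta_s$ such that $N(z)$ contains the parameters. Suppose that there is no solution in $\Theta_s$. Apply Proposition \ref{extend}(2) to the internal condition $M\models\neg\varphi$. We obtain a deformation $\beta$ that fixes the parameters, such that $\beta(y)$ is not a solution. This contradicts Corollary \ref{backforth}, and proves the claim.

\smallskip
By the Tarski--Vaught test, the claim gives $\Theta_s\prec_{m+1}\Lambda_s$. Hence $\Theta_s\prec_mM$, for every infinite $s$.

Now let $r$ be infinite. Let $\varphi(y)$ have rank at most $m$ and parameters in $\Lambda_r$, and suppose that it has a solution in $M$. The set of lengths of its solutions is internal, so it has a least element $s$. Assume that $s/r$ is infinite. Then the parameters lie in $\Gamma_s$, and there is a solution in $\Lambda_s$. By the claim, there is a solution $y\in\Theta_s$. By Proposition \ref{shorten}, some automorphism $\alpha$ of $\Theta_s$ fixes the parameters and satisfies $|\alpha(y)|<s/2$. Since $\Theta_s\prec_mM$, the element $\alpha(y)$ is a solution. This contradicts the minimality of $s$.

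So $\varphi$ has a solution in $\Lambda_r$, and the Tarski--Vaught test gives $\Lambda_r\prec_{m+1}M$. This completes the induction. Along the way we have shown that $\Theta_s\prec_{m+1}\Lambda_s$ for all $m$.
\end{proof}

\begin{rque}\label{linear}
By overspill, Theorem \ref{key} gives the linear bound announced in the introduction. For every formula $\varphi(\mathbf x,y)$ there is a constant $C$ such that, whenever $H\models\exists y\,\varphi(\mathbf h,y)$, there is a witness $y$ with $|y|\leq C(1+\max_i|h_i|)$.
\end{rque}

\begin{proof}[Proof of Theorems \ref{main} and \ref{retract}]
Let $g_n\in G$ be the elements given by (S4), and let $r_n\colon H\to G$ be the retraction that sends $t$ to $g_n$. Let $\psi(x)$ be a formula with parameters in $G$. We first show that
\begin{equation}\label{limit}
H\models\psi(t)\leftrightarrow\psi(g_n)\quad\text{for all large }n.
\end{equation}

Since $g_n$ lies in $G$ and centralises $E$, there is an automorphism of $H$ that fixes $G$ and sends $t$ to $g_nt$. So $H\models\psi(t)\leftrightarrow\psi(g_nt)$ for all $n\in\N$. Therefore $M$ satisfies the same equivalence for all $n\in\N^*$.

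Let $n$ be infinite, and put $s=|g_n|=nD$. Then $g_no$ is a point of the test ray $R_0$ other than $o$. In Proposition \ref{presentation}, we may thus assume that $g_n\in B$. The element $t$ lies in $\Gamma_s$ and centralises $E$. Hence there is an automorphism of $\Theta_s$ that sends $g_n$ to $g_nt$ and fixes all the other generators, and in particular fixes $G\leq\Gamma_s$. As $\Theta_s\prec M$, we get $M\models\psi(g_nt)\leftrightarrow\psi(g_n)$. So $M\models\psi(t)\leftrightarrow\psi(g_n)$ for every infinite $n$, and \eqref{limit} follows by overspill.

Now let $\varphi$ be a formula with parameters in $G$, and let $\mathbf h$ be a tuple in $H$. Write $\mathbf h=\mathbf w(t)$, where $\mathbf w$ is a tuple of words with coefficients in $G$. Applying \eqref{limit} to $\psi(x)=\varphi(\mathbf w(x))$, we obtain
\[H\models\varphi(\mathbf h)\leftrightarrow\varphi(r_n(\mathbf h))\quad\text{for all large }n.\]
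Since $r_n(\mathbf h)$ lies in $G$, the Tarski--Vaught test gives $G\prec H$. This is Theorem \ref{main}. The last formula then gives Theorem \ref{retract}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
The group $H$ is not virtually cyclic, and we saw in the proof of Proposition \ref{paths} that it has a loxodromic WPD element. So it is acylindrically hyperbolic, by \cite[Theorem 1.2]{Osi16}. Moreover $E(H)=E$, since $H/E$ is a non-trivial free product. We can therefore iterate Theorem \ref{main}. If $G$ is finitely generated, then $\mathrm{Hom}(G\ast_E(E\times F_k),\Z)$ has finite rank, equal to the rank of $\mathrm{Hom}(G,\Z)$ plus $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{connected}]
The centraliser of $E$ is definable and has finite index. Let $K$ be any definable subgroup of finite index. Its normal core is definable too, so we may assume that $K$ is normal. By Theorem \ref{main}, the same formula defines a normal subgroup $K'$ of $H$, with $K'\cap G=K$ and $H=GK'$. Thus $t\in gK'$ for some $g\in G$. If $u\in G$ centralises $E$, the automorphism of $H$ that fixes $G$ and sends $t$ to $ut$ preserves $gK'$. So $ut\in gK'$, and therefore $u\in K'\cap G=K$.
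\end{proof}

\section{Questions and comments}

Andr\'e and Fruchter show in \cite[Proposition 10.4]{AF22} that, if Theorem \ref{main} holds, then the following two statements are equivalent.
\begin{itemize}
\item Acylindrical hyperbolicity is not preserved under elementary equivalence among finitely generated groups.
\item Some finitely generated group $G$ that is not acylindrically hyperbolic is elementarily equivalent to $G\ast\Z$.
\end{itemize}
This equivalence no longer depends on their question. We do not decide the two statements here, but the groups of \cite{CFH25} suggest where to look.

\begin{qu}
Is there a finitely generated Tarski monster $G$ such that $G\prec G\ast\Z$?
\end{qu}

For free groups, our argument yields less than \cite{KM06,Sel06}. It gives no quantifier elimination, and its use of saturation makes it ineffective.

\begin{qu}
When $G$ is hyperbolic, can the constant $C$ of Remark \ref{linear} be computed from $\varphi$?
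\end{qu}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{And19} S.~Andr\'e. On Tarski's problem for virtually free groups. arXiv:1910.08464.

\bibitem{AF22} S.~Andr\'e and J.~Fruchter. Formal solutions and the first-order theory of acylindrically hyperbolic groups. \emph{J. Lond. Math. Soc. (2)}, 105:1012--1072, 2022. arXiv:2005.00216.

\bibitem{ALM19} N.~Avni, A.~Lubotzky and C.~Meiri. First order rigidity of non-uniform higher rank arithmetic groups. \emph{Invent. Math.}, 217:219--240, 2019.

\bibitem{BBF15} M.~Bestvina, K.~Bromberg and K.~Fujiwara. Constructing group actions on quasi-trees and applications to mapping class groups. \emph{Publ. Math. IH\'ES}, 122:1--64, 2015.

\bibitem{BBFS19} M.~Bestvina, K.~Bromberg, K.~Fujiwara and A.~Sisto. Acylindrical actions on projection complexes. \emph{Enseign. Math.}, 65:1--32, 2019. arXiv:1711.08722.

\bibitem{CFH25} R.~Coulon, F.~Fournier-Facio and M.-C.~Ho. First-order theory of torsion-free Tarski monsters. arXiv:2508.21244.

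\bibitem{DGO17} F.~Dahmani, V.~Guirardel and D.~Osin. Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. \emph{Mem. Amer. Math. Soc.}, 245(1156), 2017.

\bibitem{GLP94} D.~Gaboriau, G.~Levitt and F.~Paulin. Pseudogroups of isometries of $\mathbb R$ and Rips' theorem on free actions on $\mathbb R$-trees. \emph{Israel J. Math.}, 87:403--428, 1994.

\bibitem{Gui04} V.~Guirardel. Limit groups and groups acting freely on $\mathbb R^n$-trees. \emph{Geom. Topol.}, 8:1427--1470, 2004.

\bibitem{Gui08} V.~Guirardel. Actions of finitely generated groups on $\mathbb R$-trees. \emph{Ann. Inst. Fourier}, 58:159--211, 2008.

\bibitem{KM06} O.~Kharlampovich and A.~Myasnikov. Elementary theory of free non-abelian groups. \emph{J. Algebra}, 302:451--552, 2006.

\bibitem{Mer66} Yu.~Merzlyakov. Positive formulae on free groups. \emph{Algebra i Logika}, 5(4):25--42, 1966.

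\bibitem{MH38} M.~Morse and G.~A.~Hedlund. Symbolic dynamics. \emph{Amer. J. Math.}, 60:815--866, 1938.

\bibitem{Osi16} D.~Osin. Acylindrically hyperbolic groups. \emph{Trans. Amer. Math. Soc.}, 368:851--888, 2016.

\bibitem{RS94} E.~Rips and Z.~Sela. Structure and rigidity in hyperbolic groups I. \emph{Geom. Funct. Anal.}, 4:337--371, 1994.

\bibitem{Sel03} Z.~Sela. Diophantine geometry over groups II: completions, closures and formal solutions. \emph{Israel J. Math.}, 134:173--254, 2003.

\bibitem{Sel06} Z.~Sela. Diophantine geometry over groups VI: the elementary theory of a free group. \emph{Geom. Funct. Anal.}, 16:707--730, 2006.

\bibitem{Sel09} Z.~Sela. Diophantine geometry over groups VII: the elementary theory of a hyperbolic group. \emph{Proc. Lond. Math. Soc. (3)}, 99:217--273, 2009.

\bibitem{Sel09b} Z.~Sela. Diophantine geometry over groups IX: envelopes and imaginaries. Preprint, 2009.

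\bibitem{Sel10} Z.~Sela. Diophantine geometry over groups X: the elementary theory of free products of groups. arXiv:1012.0044.

\bibitem{WR19} R.~Weidmann and C.~Reinfeldt. Makanin--Razborov diagrams for hyperbolic groups. \emph{Ann. Math. Blaise Pascal}, 26:119--208, 2019.

\end{thebibliography}
\end{document}
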